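\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}

\title{Intervals in iterated sumsets of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a self-similar subset of the real line, and let $kK$ be its $k$-fold iterated sumset. We prove that if two of the contraction ratios are multiplicatively independent, then $kK$ contains an interval as soon as $k\dim_H K>1$. There are no exceptional parameters, and no separation condition is needed. Under the open set condition, and for $k\ge 2$, the set $kK$ has zero Lebesgue measure in all other cases.

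Among all self-similar sets, those for which the threshold fails have contraction ratios lying locally on finitely many curves. The method also shows that every projection of a planar self-similar set of dimension greater than one contains an interval, provided its orthogonal parts generate a dense subgroup of $O(2)$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

For a set $A\subset\RR$ and an integer $k\ge 1$, let $kA$ be the set of all sums of $k$ elements of $A$. Two basic questions about these sets are how fast their dimension grows with $k$, and when they first contain an interval. For arbitrary compact sets almost anything can happen: Schmeling and Shmerkin \cite{SS} showed that $\dim_H(kA)$ can be any nondecreasing sequence in $[0,1]$, and that an interval can be made to appear as soon as the value $1$ is reached. For sets of dynamical origin one expects the opposite. Their sums should be as large as a dimension count permits, unless there is an algebraic obstruction. In the case of intervals this expectation goes back to Palis \cite{Pal}, who conjectured that, generically, a sum of two dynamically defined Cantor sets either has measure zero or contains an interval.

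In this paper we confirm it for the iterated sumsets of self-similar sets, with an explicit arithmetic condition in place of genericity. Let $K$ be the attractor of the maps
\[
f_i(x)=\la_i x+d_i,\qquad 0<|\la_i|<1,\qquad i=1,\ldots,m.
\]
We call $K$ \emph{non-lattice} if $\log|\la_i|/\log|\la_j|$ is irrational for some $i,j$. The dimensions of the sumsets of such a set are known:
\[
\dim_H(kK)=\min(1,k\dim_H K),
\]
by Peres and Shmerkin \cite{PSh} for $k=2$ and by Hochman and Shmerkin \cite{HS} in general.

Much less is known about intervals. Thickness methods \cite{New,Ast,CHM,FW} show that $kK$ contains an interval for large $k$, but the number of summands they need depends on the gaps of $K$ rather than on its dimension. For two maps with ratios comparable to a small number $\la$, they need $k$ of order $1/\la$, while $1/\dim_H K$ is about $\log_2(1/\la)$. The results that reach the dimension threshold are of a different kind. Moreira and Yoccoz \cite{MY} obtained intervals for an open and dense set of pairs of nonlinear Cantor sets, and Takahashi \cite{Tak} obtained them for self-similar sets after a perturbation that increases the number of maps. Positive Lebesgue measure is known for typical parameters in various families \cite{PSo,ShSo}, and under nonlinearity hypotheses \cite{ARW}. None of these results decides the question for a given self-similar set close to the threshold. Our main result does.

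\begin{theorem}\label{main}
Let $K\subset\RR$ be a non-lattice self-similar set, and let $k\ge 2$.
\begin{enumerate}
\item If $k\dim_H K>1$, then $kK$ contains an interval. More generally, if $F:\RR^k\to\RR$ is $C^1$ and no partial derivative of $F$ vanishes at the point $z\in K^k$, then $F(z)$ lies in the closure of the interior of $F(K^k)$.
\item If $k\dim_H K<1$, or if $k\dim_H K=1$ and the open set condition holds, then $kK$ has zero Lebesgue measure.
\end{enumerate}
\end{theorem}

Thus, in case (1), the set $kK$ is the closure of its interior, and so is $t_1K+\cdots+t_kK$ for all nonzero $t_1,\ldots,t_k$. As an illustration, let $K$ be generated by $ax$ and $bx+1-b$, where $a,b>0$, $a+b<1$ and $\log a/\log b$ is irrational. Then
\[
kK\text{ contains an interval}\quad\Longleftrightarrow\quad a^{1/k}+b^{1/k}>1.
\]
For instance, $K+K$ contains an interval when $a=1/3$ and $b=1/5$, although $K$ has thickness $3/7$.

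The non-lattice condition cannot be dropped (Example \ref{ex:lattice}), but most lattice sets also satisfy the conclusion. In the next statement a system is identified with the point $(\la_i,d_i)_{i=1}^m$ of $\RR^{2m}$.

\begin{theorem}\label{resonances}
Suppose the attractor of a system has dimension greater than $1/k$. Then there are a neighborhood of this system and a finite set $\mathcal R\subset\ZZ_{>0}^m$ with the following property. If $K$ is the attractor of a system in the neighborhood, then $kK$ contains an interval, unless
\[
(|\la_1|,\ldots,|\la_m|)=(\rho^{n_1},\ldots,\rho^{n_m})
\]
for some $\rho\in(0,1)$ and some $(n_1,\ldots,n_m)\in\mathcal R$.
\end{theorem}

In the family of two maps above, the exceptions in the region $a^{1/k}+b^{1/k}>1$ therefore lie on a locally finite union of curves $a^p=b^q$. The same method applies to projections.

\begin{theorem}\label{planar}
Let $E\subset\RR^2$ be a self-similar set with $\dim_H E>1$, and suppose that the orthogonal parts of its maps generate a dense subgroup of $O(2)$. Then $F(E)$ contains an interval for every $C^1$ function $F:\RR^2\to\RR$ whose gradient is nonzero at some point of $E$. In particular, every orthogonal projection of $E$ onto a line contains an interval.
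\end{theorem}

This should be compared with Rapaport's example \cite{Rap} of a planar self-similar measure of dimension greater than one, with dense rotations and no reflections, which has singular projections.

We now describe the proof. The set $K$ contains a self-similar set $K'$ of almost the same dimension whose maps all have the same ratio. A sum of $k$ small copies of $K'$ inside $K$ is the image of $(K')^k$ under a linear functional, and the non-lattice condition makes the available functionals dense up to scaling. They form a countable set, so a statement about almost every functional is not enough. We show that there is an \emph{open} set of functionals whose images contain intervals. Openness comes from a version of the recurrent compact set criterion of \cite{MY}. To verify the criterion we have to control every slice of the set in a typical direction, and not just almost every slice. This is done by an entropy argument in the space of lines.

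The use of an open condition together with a dense set of rescalings is modeled on the proof of the dimension formula in \cite{HS}. The entropy argument relies on theorems of Shmerkin \cite{Sh} and Bourgain \cite{Bou}. The idea of raising the dimension of a random orbit step by step with a projection theorem comes from \cite{BFLM,BH}.

Section \ref{sec:intervals} contains the proofs of Theorem \ref{main}(1) and of Theorems \ref{resonances} and \ref{planar}. In Section \ref{sec:none} we prove Theorem \ref{main}(2) and give examples that show the limits of the results.

\section{Stable projections and proof of the main result}\label{sec:intervals}

\subsection{Basic facts}

We write $U\lesssim V$ if $U\le CV$ for a constant $C$ that does not depend on the scale under consideration, and $U\approx V$ if also $V\lesssim U$. For a word $u=i_1\cdots i_j$, we put $f_u=f_{i_1}\circ\cdots\circ f_{i_j}$ and $\la_u=\la_{i_1}\cdots\la_{i_j}$.

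A \emph{homogeneous system} in a Euclidean space is a family of maps $z\mapsto\la z+d$, where $\la\in(0,1)$ is fixed and $d$ ranges over a finite set $\A$ of digits. For $w\in\A^j$, the corresponding composition is $z\mapsto \la^jz+P_w$, where
\[
P_w=\sum_{i=1}^j\la^{i-1}w_i.
\]
The system is \emph{separated} if the images of its attractor are disjoint. In this case the attractor has dimension $s=\log\#\A/\log(1/\la)$, the self-similar measure $\mu$ with equal weights satisfies $\mu(B(z,\rho))\lesssim\rho^s$, and
\begin{equation}\label{eq:separated}
|P_w-P_{w'}|\gtrsim\la^j\qquad\text{for distinct }w,w'\in\A^j.
\end{equation}
See \cite{Fal} for these facts, and for the equality of the Hausdorff and box dimensions of self-similar sets. The next lemma is a variant of one in \cite{PSh}.

\begin{lemma}\label{lem:sub}
Let $E$ be a self-similar set of positive dimension in $\RR$ or $\RR^2$. In the planar case, assume that the system is homogeneous or that one of its maps reverses orientation. Then for each $\e>0$, some finite set of compositions of the maps is a separated homogeneous system of dimension greater than $\dim_H E-\e$. Each map can be made to occur the same number of times in all of these compositions.
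\end{lemma}

\begin{proof}
For small $\rho$, take at least $\rho^{-\dim_HE+\e/2}$ points of $E$ at mutual distance greater than $\rho$. For each of them choose a composition whose image of $E$ contains the point and has diameter at most $\rho/3$ and $\gtrsim\rho$. These images are disjoint. The compositions have length $O(\log(1/\rho))$, so the number of occurrences of each map, and the linear part, take at most $(\log(1/\rho))^{O(1)}$ values. Keep the largest class in which they are constant. If the common linear part involves a nontrivial planar rotation, compose on the right with a fixed map that reverses orientation. The square of the common linear part is now a positive multiple of the identity. The compositions of two members of the class form the required system if $\rho$ is small.
\end{proof}

We use two deep theorems. The first follows from \cite[Theorem 6.2 and Lemma 1.7]{Sh}.

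\begin{theorem}[Shmerkin]\label{thm:sh}
Let $\nu$ be the self-similar measure with equal weights of a homogeneous system in $\RR$ with $\#\A\ge1/\la$. Suppose there is $c>0$ such that $|P_w-P_{w'}|\ge c^j$ for all $j$ and all distinct $w,w'\in\A^j$. Then for every $\e>0$ there is $C$ such that $\nu(B(x,\rho))\le C\rho^{1-\e}$ for all $x$ and $\rho$.
\end{theorem}

The second is the discretized projection theorem \cite{Bou}, in the form of \cite[Theorem 1]{He}. Here $N_\delta$ denotes the $\delta$-covering number.

\begin{theorem}[Bourgain]\label{thm:bou}
Given $\alpha\in(0,2)$ and $\gamma>0$, there is $\e_0>0$ such that the following holds for small $\delta$. Let $S$ be a subset of the unit disc, and $\vartheta$ a probability measure on directions. Suppose that $N_\delta(S)\ge\delta^{-\alpha+\e_0}$, and that for all $\rho\ge\delta$, all points $z$ and all directions $e$,
\[
N_\delta(S\cap B(z,\rho))\le\delta^{-\e_0}\rho^\gamma N_\delta(S),\qquad
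\vartheta(B(e,\rho))\le\delta^{-\e_0}\rho^\gamma.
\]
Then for all directions outside a set of $\vartheta$-measure at most $\delta^{\e_0}$, and for all $S'\subset S$ with $N_\delta(S')\ge\delta^{\e_0}N_\delta(S)$, the projection of $S'$ has $\delta$-covering number at least $\delta^{-\alpha/2-\e_0}$.
\end{theorem}

If $\e_0$ works for $\alpha$, then $\e_0/2$ works for all $\alpha'$ within $\e_0/2$ of $\alpha$. Hence $\e_0$ can be chosen uniformly on compact subsets of $(0,2)$.

\subsection{Stable functionals}

A linear functional $\pi$ is \emph{stable} for a homogeneous system if there are a nonempty bounded open set $U\subset\RR$, an integer $N\ge1$ and $\eta>0$ such that
\begin{equation}\label{eq:stable}
\text{for each $y\in U$ there is $w\in\A^N$ with }\ B\big(\la^{-N}(y-\pi P_w),\eta\big)\subset U.
\end{equation}
After halving $\eta$, this condition survives small changes of $\pi$, of $\la$ and of the digits. If $\pi$ is stable for a system consisting of compositions of a fixed length, then it is stable for the original system.

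\begin{lemma}\label{lem:C1}
Let $\pi$ be stable for a homogeneous system with attractor $E$, and let $R$ be a closed ball that contains the origin and is sent into itself by all the maps. There is $\e>0$ such that $F(E)$ contains an interval whenever $F$ is $C^1$ and $\|dF-\pi\|\le\e$ on $R$.
\end{lemma}

\begin{proof}
We show that $F(E)\supset F(0)+U$. Fix $x\in F(0)+U$. We construct words of length $jN$, each extending the previous one, whose associated points $z_j\in R$ satisfy
\[
y_j:=\la^{-jN}(x-F(z_j))\in U.
\]
Start with the empty word and $z_0=0$. Given $z_j$, append the word $w$ provided by \eqref{eq:stable} for $y_j$. Then $z_{j+1}=z_j+\la^{jN}P_w$, and by the mean value theorem
\[
\big|y_{j+1}-\la^{-N}(y_j-\pi P_w)\big|\le\e\la^{-N}\operatorname{diam}R.
\]
So $y_{j+1}\in U$ if $\e$ is small. Since $U$ is bounded, the point $z=\lim z_j\in E$ satisfies $F(z)=x$.
\end{proof}

The main work is to prove that stable functionals exist.

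\begin{prop}\label{prop:stable}
For a separated homogeneous system in $\RR^2$ of dimension greater than $1$, the functional $\pi_\theta(z_1,z_2)=z_1+\theta z_2$ is stable for almost every $\theta\in[0,1]$.
\end{prop}

The proof takes up the next three subsections. Throughout them the system is fixed, its dimension is $1+\ka$ with $0<\ka\le 1$, and $\mu_\theta$ is the image of $\mu$ under $\pi_\theta$. Logarithms and entropies are taken to base $1/\la$.

\subsection{Slices and their entropies}

Let $M$ be the maximum of $(|d_1|+|d_2|)/(1-\la)$ over the digits $(d_1,d_2)$, so that $\mu_\theta$ is supported on $[-M,M]$ for $\theta\in[0,1]$. A pair $(\theta,x)$ represents the line $\pi_\theta z=x$. Seen from the cylinder of $w\in\A^j$, this line becomes $(\theta,y_w)$, where
\[
y_w=y_w(\theta,x)=\la^{-j}(x-\pi_\theta P_w).
\]
Call $w$ \emph{admissible} for $(\theta,x)$ if $|y_w|<M+1$. If $uv$ is admissible for $(\theta,x)$, then so is $u$, and $v$ is admissible for $(\theta,y_u)$.

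By \eqref{eq:separated}, for distinct $w,w'\in\A^j$ the set of $\theta\in[0,1]$ with $|\pi_\theta(P_w-P_{w'})|\le\la^{6j}$ has measure $O(\la^{5j})$. There are at most $\la^{-4j}$ such pairs. By the Borel--Cantelli lemma, for almost every $\theta$ we have
\begin{equation}\label{eq:expsep}
|\pi_\theta(P_w-P_{w'})|\gtrsim\la^{6j}\qquad\text{for all $j$ and all distinct }w,w'\in\A^j,
\end{equation}
and then Theorem \ref{thm:sh} applies to $\mu_\theta$. Fix a compact set $\Theta\subset[0,1]$ on which the constant in \eqref{eq:expsep}, and the constant in Theorem \ref{thm:sh} for each $\e$, are uniform. Its measure can be taken arbitrarily close to $1$, so it is enough to consider $\theta\in\Theta$. For each fixed $C$, uniformly in $\theta\in\Theta$ and $x\in\RR$,
\begin{equation}\label{eq:count}
\#\{w\in\A^j:|x-\pi_\theta P_w|\le C\la^j\}\le\la^{-\ka j-o(j)}.
\end{equation}
Indeed, each such word contributes mass $\la^{(1+\ka)j}$ to the ball with center $x$ and radius $(C+M)\la^j$.

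The following proposition says that, in a typical direction, no line has many descendants in a given small set of lines.

\begin{prop}\label{prop:avoid}
For every $\sigma>0$ there are an integer $L$ and $c>0$ such that the following holds for all large $n$. If an open set $Z\subset\RR^2$ can be covered by $\la^{-(2-\sigma)n}$ squares of side $\la^n$, then
\[
\int_\Theta\sup_{x\in\RR}\#\{w\in\A^{Ln}\text{ admissible}:(\theta,y_w)\in Z\}\,d\theta\le\la^{-\ka Ln+cn}.
\]
\end{prop}

Suppose that this fails for some $\sigma$ and some $L$, whatever the value of $c$. We will reach a contradiction if $L$ is large in terms of $\sigma$ and $\ka$. All conditions are open, so the supremum is attained at a rational $x$, which can be chosen measurably in $\theta$. Thus, along a sequence $n\to\infty$, we have sets $Z_n$ as in the statement, functions $x_n(\theta)$, and sets $\Omega_n\subset\Theta\times\A^{Ln}$ with
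\begin{equation}\label{eq:large}
|\Omega_n|\ge\la^{-\ka Ln+o(n)}.
\end{equation}
Here $|\cdot|$ is the product of Lebesgue and counting measures. For each $(\theta,w)\in\Omega_n$, the word $w$ is admissible for $(\theta,x_n(\theta))$ and $(\theta,y_w)\in Z_n$.

Choose $(\theta,w)$ uniformly from $\Omega_n$. The parameters $a,b,r,t,u,\tau$ below are nonnegative rational numbers. For $a\le b\le L$, let $W_{a,b}$ be the block of letters of $w$ in the positions $(\lfloor an\rfloor,\lfloor bn\rfloor]$, and put
\[
y_a=y_{W_{0,a}}(\theta,x_n(\theta)),\qquad X_a=(\theta,y_a),\qquad (q_{a,b},p_{a,b})=P_{W_{a,b}}.
\]
Then
\begin{equation}\label{eq:step}
y_b=\la^{\lfloor an\rfloor-\lfloor bn\rfloor}\,(y_a-\theta p_{a,b}-q_{a,b}).
\end{equation}
Let $[V]_r$ denote the dyadic interval or square containing $V$ whose side is the largest power of $2$ not exceeding $\la^{rn}$. By a \emph{variable} we mean a finite tuple formed from
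\[
W_{a,b},\qquad[\theta]_r,\qquad[y_a]_r,\qquad[p_{a,b}]_r,\qquad[y_a-\theta p_{a,b}]_r.
\]
There are countably many variables, and each takes $\la^{-O(n)}$ values. We write $\PP(V)$ for the probability of the value that $V$ takes; this is itself random.

After shrinking $\Omega_n$ without losing \eqref{eq:large}, and passing to a subsequence, we may assume that for each variable $V$ there is a number $h(V)$ with
\begin{equation}\label{eq:regular}
-\tfrac1n\log\PP(V)\longrightarrow h(V)\qquad\text{in probability}.
\end{equation}
To see this, take a list of variables that grows slowly with $n$ and exhausts all of them. Outside a set of probability $o(1)$, the quantities $-\log\PP(V)$ for the listed variables are $O(n)$. So there is a subset of probability $\la^{o(n)}$ on which their integer parts are all constant. Replace $\Omega_n$ by this subset, and let $\PP'$ be the new probability. Then $\PP'(V)\le\la^{-o(n)}\PP(V)$, while the event $\PP'(V)\le\la^{\sqrt n}\,\PP(V)$ has $\PP'$-probability at most $\la^{\sqrt n}$. A diagonal argument now gives \eqref{eq:regular}.

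It follows that $h(V)=\lim H(V)/n$, where $H$ is Shannon entropy. Thus $h$ and $h(V'\mid V)=h(V,V')-h(V)$ obey the usual entropy inequalities, and variables that determine each other up to $O(1)$ choices are interchangeable. Define the \emph{deficiency}
\[
D(a,r)=2r-h([X_a]_r)\ge0.
\]
Since $X_L\in Z_n$, we have
\begin{equation}\label{eq:start}
D(L,1)\ge\sigma.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $W=W_{a,a+t}$, and let $V,V'$ be variables that are functions of $X_a$.
\begin{enumerate}
\item $h([\theta]_r)=r$. In particular $D(a,r)\le r$.
\item If $V$ determines $[X_a]_t$, then
\[
h(W\mid V)=\ka t\qquad\text{and}\qquad h(V'\mid V,W)=h(V'\mid V).
\]
\item $h([p_{a,a+t}]_\tau\mid V)\ge\ka\tau$ for $\tau\le t$.
\item $D(a,r)\le(1-\ka/6)r$ if $a\ge r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:count} and \eqref{eq:large}, the density of $\theta$ is at most $\la^{-o(n)}$. This gives (1).

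By \eqref{eq:large}, for each $\e>0$ the section of $\Omega_n$ over $\theta$ has at least $\la^{-(\ka L-\e)n}$ elements with probability $1-o(1)$. Hence $H(w\mid\theta)\ge\ka Ln-o(n)$. On the other hand, by \eqref{eq:count}, the entropy of a block of length $j$, given $\theta$ and the preceding letters, is at most $\ka j+o(n)$. Splitting $w$ into three blocks, we get
\begin{equation}\label{eq:blocks}
H(W_{a,b}\mid\theta,W_{0,a})=\ka(b-a)n+o(n).
\end{equation}
Since $X_a$ is a function of $(\theta,W_{0,a})$, it follows that $h(W\mid V)\ge\ka t$. If $[X_a]_t$ is given, choose a point $(\theta',y')$ of this square with $\theta'\in\Theta$. Then $|y'-\pi_{\theta'}P_W|\lesssim\la^{tn}$, and \eqref{eq:count} gives the reverse inequality. The same applies to $(V,V')$ in place of $V$. So $h(W\mid V,V')=h(W\mid V)$, which is equivalent to the second identity in (2).

Given $\theta$ and $W_{0,a}$, the point $P_W$ lies within $O(\la^{tn})$ of a known line. Therefore $[p_{a,a+t}]_\tau$ determines $P_W$ up to $O(\la^{\tau n})$, and by \eqref{eq:separated} it determines $W_{a,a+\tau}$ up to $O(1)$ choices. So (3) follows from \eqref{eq:blocks}.

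Finally, given $\theta$ and $W_{0,a-r/6}$, distinct values of $W_{a-r/6,a}$ give values of $y_a$ at distance $\gtrsim\la^{rn}$, by \eqref{eq:expsep}. Hence $H([y_a]_r\mid\theta)\ge\ka rn/6-o(n)$, and (4) follows from (1).
\end{proof}

\subsection{Growth of the deficiency}

We will show that the relative deficiency $D(a,r)/r$ increases by a definite amount when we go back in time and double $r$. For $0<t\le r$, put
\begin{align*}
B(a,r,t)&=h\big([y_a]_r\bigm|[y_a]_{r-t},[\theta]_r\big),\\
J(a,r,t)&=h\big([X_a]_{r+t}\bigm|[X_a]_r\big),\\
\Pi(a,r,t)&=h\big([y_a-\theta p_{a,a+t}]_{r+t}\bigm|[X_a]_r,W_{a,a+t}\big),
\end{align*}
the last when $a+t\le L$. Thus $J$ is the entropy of a magnified piece of the distribution of $X_a$, and $\Pi$ is the entropy of its projection in the direction selected by the next block. Since $y_a$ is bounded, Lemma \ref{lem:basic}(1) gives
\begin{equation}\label{eq:BD}
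B(a,t,t)=t-D(a,t).
\end{equation}

\begin{lemma}\label{lem:flow}
For $0<t\le r$, and whenever all times are in $[0,L]$,
\begin{enumerate}
\item $\Pi(a,r,t)\le B(a+t,r,t)$;
\item $D(a,r+t)\ge D(a+t,r)+t-J(a,r,t)+\Pi(a,r,t)$;
\item $B(a,r+u,t)\le B(a+u,r,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=W_{a,a+t}$, $C=[X_a]_r$ and $V=[y_a-\theta p_{a,a+t}]_{r+t}$. By \eqref{eq:step}, when $W$ and $[\theta]_r$ are given, $[y_{a+t}]_r$ is interchangeable with $V$, and $[y_{a+t}]_{r-t}$ is interchangeable with $[y_a]_r$. So additional conditioning on $W$ turns $B(a+t,r,t)$ into $\Pi(a,r,t)$. This proves (1).

For the same reason,
\[
h([X_{a+t}]_r)\ge h([X_{a+t}]_r\mid W)=h(C,V\mid W)=h(C\mid W)+\Pi(a,r,t).
\]
We have $h(W)\le(1+\ka)t$, and $h(W\mid C)=\ka t$ by Lemma \ref{lem:basic}(2). Thus
\[
h(C\mid W)\ge h(C)-t=h([X_a]_{r+t})-J(a,r,t)-t,
\]
and (2) follows.

For (3), condition further on $[\theta]_{r+u}$ and $W_{a,a+u}$, and use \eqref{eq:step}:
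\[
B(a+u,r,t)\ge h\big([y_a]_{r+u}\bigm|[y_a]_{r+u-t},[\theta]_{r+u},W_{a,a+u}\big).
\]
The first two conditions determine $[X_a]_u$. By Lemma \ref{lem:basic}(2), the third can be removed.
\end{proof}

\begin{lemma}\label{lem:proj}
Let $0<t\le r$ and $a+t\le L$, and write $J=J(a,r,t)$, $\Pi=\Pi(a,r,t)$.
\begin{enumerate}
\item $\Pi\ge J/2$.
\item For each $\gamma\in(0,\ka]$ there is $c>0$, depending only on $\gamma$, with the following property. If $J\le(2-\gamma)t$ and $h([X_a]_{r+\tau}\mid[X_a]_r)\ge\gamma\tau$ for all $\tau\le t$, then $\Pi\ge J/2+ct$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep the notation $W,C,V$ of the last proof, and put
\[
X=[X_a]_{r+t},\quad p=p_{a,a+t},\quad\delta=\la^{tn},\quad\alpha=J/t,\quad\beta=\Pi/t.
\]
Let $\e$ be the reciprocal of a large integer, and let $\tau$ range over $\{\e,2\e,\ldots,1\}$. From now on all probabilities are conditional on $C$. By \eqref{eq:regular} and Lemma \ref{lem:basic}(2),(3), the event $G$ that
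\begin{gather*}
\delta^{\alpha+\e}\le\PP(X)\le\delta^{\alpha-\e},\qquad\PP(X\mid W)\le\delta^{\alpha-\e},\\
\PP(V\mid W)\ge\delta^{\beta+\e},\qquad\PP([p]_{\tau t})\le\delta^{\ka\tau-\e}\ \text{ for all }\tau
\end{gather*}
has probability at least $1/2$ for some value of $C$, if $n$ is large. In case (2) we can also include in $G$ the conditions $\PP([X_a]_{r+\tau t})\le\delta^{\gamma\tau-\e}$. Fix such a value of $C$, and rescale this square to the square of side $1$ centered at the origin.

Let $S$ be the set of centers of the squares $X$ that occur in $G$. Its points are $\gtrsim\delta$ apart, and
\[
\delta^{-\alpha+\e}/2\le\#S\le\delta^{-\alpha-\e}.
\]
The values of $W$ with $\PP(G\mid W)\ge1/4$ have total probability at least $1/4$. Let $\vartheta$ be the distribution of $W$ conditioned to take such a value. For every interval $I$ of length at least $\delta$,
\begin{equation}\label{eq:frostman}
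\vartheta\{p\in I\}\lesssim\delta^{-2\e}|I|^\ka.
\end{equation}
For $W$ in the support of $\vartheta$, let $S_W\subset S$ consist of the centers that occur in $G$ together with $W$. Then $\#S_W\ge\delta^{-\alpha+\e}/4$. Only $\delta^{-\beta-\e}$ values of $V$ can occur in $G$ together with $W$, so
\begin{equation}\label{eq:smallproj}
N_\delta\{y-p\theta:(\theta,y)\in S_W\}\lesssim\delta^{-\beta-\e}.
\end{equation}

(1) Choose $W,W'$ independently according to $\vartheta$, with corresponding values $p,p'$. By the Cauchy--Schwarz inequality,
\[
\EE\,\#(S_W\cap S_{W'})\ge\frac{(\EE\,\#S_W)^2}{\#S}\gtrsim\delta^{-\alpha+3\e}.
\]
By \eqref{eq:frostman}, the pairs with $|p-p'|<\delta^{7\e/\ka}$ contribute $O(\delta^{-\alpha+4\e})$. Hence some pair has $|p-p'|\ge\delta^{7\e/\ka}$ and $\#(S_W\cap S_{W'})\gtrsim\delta^{-\alpha+3\e}$. If both $y-p\theta$ and $y-p'\theta$ are known up to $\delta$, then there are $O(\delta^{-7\e/\ka})$ possibilities for $(\theta,y)\in S$. So \eqref{eq:smallproj} gives $\alpha\le2\beta+O(\e)$. Let $\e\to0$.

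(2) Here $\alpha\in[\gamma,2-\gamma]$. The additional conditions in $G$ give
\[
\#(S\cap B(z,\rho))\lesssim\delta^{-4\e}\rho^\gamma\,\#S\qquad(\rho\ge\delta),
\]
and we also have $\#S_W\gtrsim\delta^{2\e}\#S$. Since $p$ is bounded, \eqref{eq:frostman} is a non-concentration estimate for the directions of the projections $(\theta,y)\mapsto y-p\theta$. Take $\e_0$ from Theorem \ref{thm:bou}, uniformly for $\alpha\in[\gamma,2-\gamma]$, and take $\e\le\e_0/5$. The theorem applies, and comparison with \eqref{eq:smallproj} gives $\beta+\e\ge\alpha/2+\e_0$. So $c=\e_0/2$ works.
\end{proof}

The first part of this lemma supplies the non-concentration needed in the second. Let $L_0=3+24/\ka$.

\begin{lemma}\label{lem:nonconc}
If $0<t\le r$ and $L_0r\le a\le L$, then $B(a,r,t)\ge\ka t/12$.
\end{lemma}

\begin{proof}
Write $B=B(a,r,t)$. By Lemmas \ref{lem:flow} and \ref{lem:proj}(1), as long as $(i+1)t\le a$,
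\[
D(a-(i+1)t,r+(i+1)t)-D(a-it,r+it)\ge t-B(a-it,r+it,t)\ge t-B.
\]
Let $j$ be the least integer with $jt\ge12r/\ka$. Then $a-jt\ge r+jt$, so Lemma \ref{lem:basic}(4) gives
\[
j(t-B)\le D(a-jt,r+jt)\le\Big(1-\frac\ka6\Big)\Big(1+\frac\ka{12}\Big)jt\le\Big(1-\frac\ka{12}\Big)jt.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:avoid}]
Let $c$ be given by Lemma \ref{lem:proj}(2) for $\gamma=\min(2\sigma,\ka/12)$. We claim that if $\sigma'\ge\sigma$ and $(2L_0+1)t\le a\le L$, then
\begin{equation}\label{eq:double}
D(a,t)\ge\sigma't\quad\Longrightarrow\quad D(a-t,2t)\ge(\sigma'+c)\,2t.
\end{equation}
Write $J$ and $\Pi$ for the values at $(a-t,t,t)$. By Lemma \ref{lem:flow}(1) and \eqref{eq:BD}, $\Pi\le(1-\sigma')t$. Hence $J\le(2-2\sigma)t$ by Lemma \ref{lem:proj}(1). For $0<\tau\le t$, Lemma \ref{lem:nonconc} gives
\[
h([X_{a-t}]_{t+\tau}\mid[X_{a-t}]_t)\ge B(a-t,t+\tau,\tau)\ge\ka\tau/12.
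\]
So $J\le2\Pi-2ct$ by Lemma \ref{lem:proj}(2). Now Lemma \ref{lem:flow}(2) gives
\[
D(a-t,2t)\ge\sigma't+t-\Pi+2ct\ge2\sigma't+2ct,
\]
which is the claim.

Let $i=\lceil1/c\rceil$, and suppose that $L\ge(2L_0+2)2^i$. Starting from \eqref{eq:start} and applying \eqref{eq:double} with $t=1,2,\ldots,2^{i-1}$, we obtain
\[
D(L-2^i+1,2^i)\ge(\sigma+ic)2^i>2^i.
\]
This contradicts Lemma \ref{lem:basic}(1).
\end{proof}

\subsection{Existence of stable functionals}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Let $\varphi\ge0$ be smooth, with integral $1$ and support in $(-1,1)$. Put
\[
G_j(\theta,x)=\int\la^{-j}\varphi\big(\la^{-j}(x-\pi_\theta z)\big)\,d\mu(z),\qquad g_j=G_{j+1}-G_j.
\]
By self-similarity,
\begin{equation}\label{eq:selfsim}
G_{i+j}(\theta,x)=\la^{\ka i}\sum_{w\in\A^i}G_j(\theta,y_w),
\end{equation}
and the same identity holds for $g$. For $\theta\in\Theta$, only admissible words contribute, and $|g_j|\le\la^{-o(j)}$ by Theorem \ref{thm:sh}.

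We first recall the classical $L^2$ estimate. The function $\psi=\la^{-1}\varphi(\cdot/\la)-\varphi$ has mean zero, so $|\widehat\psi(\xi)|\lesssim\min(|\xi|,|\xi|^{-1})$. The bound on the $\mu$-measure of balls gives $\int_{B(0,R)}|\widehat\mu|^2\lesssim R^{1-\ka}$ for $R\ge1$; see \cite[Section 3.8]{Mat}. Apply Plancherel's theorem in $x$, substitute $\zeta=\theta\xi$, and sum over dyadic ranges of $|\xi|$. We get
\begin{equation}\label{eq:L2}
\int_{-3}^3\int|g_j|^2\,dx\,d\theta=\iint_{|\zeta|\le3|\xi|}|\widehat\mu(\xi,\zeta)|^2\,|\widehat\psi(\la^j\xi)|^2\,\frac{d\zeta\,d\xi}{|\xi|}\lesssim\la^{\ka j}.
\end{equation}

Take $L$ and $c$ from Proposition \ref{prop:avoid} with $\sigma=\ka/7$. For a large integer $T$, put $n=\lceil3T/(3L+1)\rceil$ and $j=T-Ln$. Then $n/3-O(1)\le j\le n/3$. Let
\[
Z=\{(\theta,y):|\theta|<2,\ |g_j(\theta,y)|>\la^{\ka j/4}\}.
\]
The gradient of $g_j$ is $O(\la^{-2j})$, so $|g_j|>\la^{\ka j/4}/2$ on every square of side $\la^n$ that meets $Z$. By \eqref{eq:L2}, the number of such squares in a grid is $O(\la^{-2n+\ka j/2})$, which is less than $\la^{-(2-\sigma)n}$. Use \eqref{eq:selfsim} for $g$ with $i=Ln$, and split the sum according to whether $(\theta,y_w)\in Z$. By \eqref{eq:count} and Proposition \ref{prop:avoid},
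\[
\int_\Theta\sup_x|g_T(\theta,x)|\,d\theta\le\la^{\ka j/4-o(T)}+\la^{cn-o(T)}.
\]
This is summable in $T$. Hence, for almost every $\theta\in\Theta$, the functions $G_T(\theta,\cdot)$ converge uniformly to a continuous density $G$ of $\mu_\theta$.

Fix such a $\theta$, and let $U=\{G>1/(16M)\}$. This set is open and bounded, and it is nonempty because $G$ is supported on $[-M,M]$ and has integral $1$. By uniform continuity, there is $N$ such that $G\le2G(y)$ on $B(y,2M\la^N)$ for every $y\in U$.

Let $y\in U$, and write $y_w=y_w(\theta,y)$. Each $w\in\A^N$ with $|y_w|\le M$ contributes mass $\la^{(1+\ka)N}$ to $B(y,2M\la^N)$. So there are at most $8M\la^{-\ka N}G(y)$ such words. On the other hand, \eqref{eq:selfsim} gives
\[
G(y)=\la^{\ka N}\sum_{w\in\A^N}G(y_w).
\]
Therefore some $y_w$ belongs to $\{G\ge1/(8M)\}$. This is a compact subset of $U$ that does not depend on $y$, so \eqref{eq:stable} holds.
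\end{proof}

\begin{prop}\label{prop:dense}
For a homogeneous system in $\RR^k$ whose attractor $E$ has dimension greater than $1$, the stable functionals form an open and dense set.
\end{prop}

\begin{proof}
We have already noted openness. Let $O$ be a nonempty open set of functionals. By the Marstrand--Mattila projection theorem \cite[Chapter 5]{Mat}, there is a linear map $\Lambda=(\ell_0,\ell_1):\RR^k\to\RR^2$ with $\ell_0\in O$ and $\dim_H\Lambda(E)>1$. The set $\Lambda(E)$ is the attractor of a homogeneous system. By Lemma \ref{lem:sub}, some compositions of a fixed length form a separated homogeneous system of dimension greater than $1$. By Proposition \ref{prop:stable}, $\ell_0+\theta\ell_1$ is stable for the original system for almost every $\theta\in[0,1]$. It belongs to $O$ when $\theta$ is small.
\end{proof}

\subsection{Proof of the main result}

We return to the maps $f_1,\ldots,f_m$ and to natural logarithms. Let $\Gamma$ be the additive group generated by the numbers $2\log|\la_i|$. It is dense exactly when $K$ is non-lattice.

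\begin{lemma}\label{lem:steer}
Given $\gamma_1,\ldots,\gamma_k\in\Gamma$, there are words $v_1,\ldots,v_k$ and an arbitrarily small $\rho>0$ such that $\la_{v_i}=\rho e^{\gamma_i}$ for all $i$.
\end{lemma}

\begin{proof}
Write $e^{\gamma_i}=\la_{u_i}/\la_{u_i'}$, where the words $u_i,u_i'$ have positive ratios. Let $v_i$ be the concatenation of $u_i$, of all $u_j'$ with $j\ne i$, and of a common long word with positive ratio.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Lemma \ref{lem:sub}, $K$ contains the attractor $K'$ of a separated homogeneous system with $k\dim_HK'>1$. Then $E=(K')^k$ is the attractor of a homogeneous system in $\RR^k$, and $\dim_HE>1$. Let $b_i=\partial_iF(z)$. By Proposition \ref{prop:dense}, there is a stable functional $\pi=(\pi_1,\ldots,\pi_k)$ with $\pi_i/b_i>0$ for all $i$. Let $R$ and $\e$ be as in Lemma \ref{lem:C1}.

Let $\eta>0$. Choose words $u_i$ with positive ratios such that $f_{u_i}(K)\subset B(z_i,\eta)$. Since $\Gamma$ is dense, Lemma \ref{lem:steer} gives words $v_i$ and an arbitrarily small $\rho>0$ with
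\[
|\rho^{-1}\la_{u_iv_i}b_i-\pi_i|<\eta\qquad(i=1,\ldots,k).
\]
The map $\Phi(x)=(f_{u_1v_1}(x_1),\ldots,f_{u_kv_k}(x_k))$ sends $E$ into $K^k$. If $\rho$ is small, it sends $R$ into an $O(\eta)$-neighborhood of $z$. Hence, for small $\eta$, the differential of $\rho^{-1}F\circ\Phi$ is within $\e$ of $\pi$ on $R$. By Lemma \ref{lem:C1}, $F(\Phi(E))$ contains an interval. This interval lies in $F(K^k)$, within $O(\eta)$ of $F(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resonances}]
Apply Lemma \ref{lem:sub} to the given system, as in the last proof. Each map occurs equally often in all the chosen compositions. So for every nearby system, the same compositions have a common positive ratio. Their $k$-fold product is a homogeneous system whose ratio and digits vary continuously, and whose attractor $E$ lies in $K^k$.

Choose a functional $\pi$ with positive coefficients which is stable for the product associated with the given system. There are $\eta>0$ and a neighborhood of the given system throughout which every $\pi'$ with $\max_i|\log(\pi_i'/\pi_i)|\le\eta$ is stable. We may assume that the $|\la_i|$ are bounded away from $0$ on this neighborhood.

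Take a system in the neighborhood, and suppose that $\Gamma$ meets every interval of length $\eta$. Choose $\gamma_i\in\Gamma$ within $\eta$ of $\log\pi_i$, put $\pi_i'=e^{\gamma_i}$, and take $v_i$ and $\rho$ from Lemma \ref{lem:steer}. Then $kK\supset\sum_if_{v_i}(K)$ contains a translate of $\rho\,\pi'(E)$, which contains an interval by Lemma \ref{lem:C1}. In the remaining case $\Gamma=c\ZZ$ with $c\ge\eta$. Then $|\la_i|=(e^{-c/2})^{n_i}$ with positive integers $n_i\le2\eta^{-1}\log(1/|\la_i|)$, and there are finitely many possibilities for them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
One of the maps reverses orientation. By Lemma \ref{lem:sub} and Proposition \ref{prop:stable}, $E$ contains the attractor of a homogeneous system with a stable functional $\pi\ne0$. Let $z\in E$ satisfy $dF(z)\ne0$, and choose a word $u$ such that $f_u(E)$ is contained in a small neighborhood of $z$. A closed subsemigroup of a compact group is a group, so the orthogonal parts of the compositions are dense in $O(2)$. Hence there are arbitrarily long words $v$ for which $dF(z)\circ df_{uv}$, suitably normalized, is as close to $\pi$ as we wish. Lemma \ref{lem:C1} applies to the corresponding multiple of $F\circ f_{uv}$.
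\end{proof}

\section{Sumsets without intervals}\label{sec:none}

We now complete the proof of Theorem \ref{main}. In the critical case the measure is destroyed by overlaps that come from the commutativity of addition. For two summands, results of this kind are due to Ero\u{g}lu \cite{Ero}.

\begin{proof}[Proof of Theorem \ref{main}(2)]
The Hausdorff and box dimensions of $K$ agree, so $\dim_H(kK)\le k\dim_HK$. This settles the case $k\dim_HK<1$.

Suppose that $\dim_HK=1/k$ and that the open set condition holds. Let $\nu$ be the $k$-th power of the normalized Hausdorff measure on $K$. Then $\nu(B(z,\rho))\approx\rho$ for $z\in K^k$ and $\rho\le1$, so $\nu$ is comparable to one-dimensional Hausdorff measure on $K^k$. Let $\Sigma$ be the sum of the coordinates, and fix an integer $j$. We claim that every such ball $B(z,\rho)$ contains a compact set $Q\subset K^k$ with
\begin{equation}\label{eq:overlap}
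\nu(Q)\ge c_j\rho,\qquad\operatorname{diam}\Sigma(Q)\le C2^{-j}\nu(Q),
\end{equation}
where $c_j>0$ does not depend on the ball, and $C$ depends neither on the ball nor on $j$.

By Lemma \ref{lem:sub}, there are two compositions $\phi_0,\phi_1$ with the same ratio $\la>0$ and with disjoint images of $K$. Choose words $u_1,\ldots,u_k$ with positive ratios comparable to $\rho$, such that $\prod_if_{u_i}(K)\subset B(z,\rho)$. By Lemma \ref{lem:steer} and the density of $\Gamma$, we can extend $u_1$ and $u_2$, using words from a finite list that depends only on $j$, so that the ratios stay positive and $|\la_{u_2}/\la_{u_1}-1|\le\la^j$. Extend the other words so that $|\la_{u_i}|\approx\la^j\la_{u_1}$ for $i\ge3$. For $e\in\{0,1\}^j$, let $\bar e$ be the complementary word, and put
\[
Q=\bigcup_{e\in\{0,1\}^j}f_{u_1}\phi_e(K)\times f_{u_2}\phi_{\bar e}(K)\times\prod_{i\ge3}f_{u_i}(K).
\]
The union is disjoint, so $\nu(Q)\approx2^j\la^j\la_{u_1}$. Since $\phi_e(0)+\phi_{\bar e}(0)$ does not depend on $e$, we have $\operatorname{diam}\Sigma(Q)\lesssim\la^j\la_{u_1}$. This proves \eqref{eq:overlap}.

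Every relatively open subset of $K^k$ contains finitely many disjoint balls that carry a fixed proportion of its measure. Take a set $Q$ in each ball, remove these sets, and repeat. In this way $\nu$-almost all of $K^k$ is covered by disjoint sets satisfying \eqref{eq:overlap}. The image under $\Sigma$ of the remainder has zero Lebesgue measure. Hence $kK$ has measure at most $C2^{-j}$, for every $j$.
\end{proof}

The following example shows that some arithmetic condition is needed in Theorem \ref{main}(1).

\begin{example}\label{ex:lattice}
For every $k\ge2$ there is a self-similar set $K$ with $k\dim_HK>1$ and $\dim_H(kK)<1$.
\end{example}

\begin{proof}[Construction]
Take $k+1<1/\la<2^k$, and let $K$ be generated by $\la x$ and $\la x+1$. Then $\dim_HK=\log2/\log(1/\la)>1/k$. The set $kK$ is generated by the $k+1$ maps $\la x+i$, $0\le i\le k$, so its dimension is $\log(k+1)/\log(1/\la)<1$.
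\end{proof}

For two different self-similar sets, the dimension formula of \cite{PSh} only requires a ratio of the first to be multiplicatively independent of a ratio of the second. This condition does not produce intervals. The mechanism is the one used for measures by Nazarov, Peres and Shmerkin \cite{NPS}.

\begin{example}
Let $A$ and $B$ be the sets of points of $[0,1]$ with digits $0$ and $1$ only, in bases $3$ and $4$ respectively. Although $\dim_HA+\dim_HB>1$, the set $A+tB$ has empty interior for a residual set of $t>0$.
\end{example}

\begin{proof}
We have $A\subset3^{-n}(\ZZ+[0,\frac12])$ and $B\subset4^{-j}(\ZZ+[0,\frac13])$ for all $n,j\ge0$. If $t=4^j/3^n$, then $A+tB\subset3^{-n}(\ZZ+[0,\frac56])$. Given an interval $I$, the set of $t$ with $I\not\subset A+tB$ is open. It contains $4^j/3^n$ for all $j$ and all large $n$, so it is dense. Intersect over all $I$ with rational endpoints.
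\end{proof}

\begin{remark}
We do not know whether $K_1+K_2$ contains an interval whenever $K_1$ is non-lattice, $K_2$ is a different self-similar set, and $\dim_HK_1+\dim_HK_2>1$. Our proof needs homogeneous subsystems of the summands with exactly the same ratio, so that the functional does not change from one scale to the next. This is automatic for iterated sumsets, but not for general sums. The proof also gives no lower bound for the length of the intervals that it finds.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem{Ast} S. Astels, \emph{Cantor sets and numbers with restricted partial quotients}, Trans. Amer. Math. Soc. \textbf{352} (2000), 133--170.

\bibitem{BH} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

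\bibitem{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011), 231--280.

\bibitem{CHM} C. Cabrelli, K. Hare and U. Molter, \emph{Sums of Cantor sets yielding an interval}, J. Aust. Math. Soc. \textbf{73} (2002), 405--418.

\bibitem{Ero} K. I. Ero\u{g}lu, \emph{On the arithmetic sums of Cantor sets}, Nonlinearity \textbf{20} (2007), 1145--1161.

\bibitem{Fal} K. Falconer, \emph{Techniques in fractal geometry}, Wiley, 1997.

\bibitem{FW} D.-J. Feng and Y.-F. Wu, \emph{On arithmetic sums of fractal sets in $\RR^d$}, J. Lond. Math. Soc. \textbf{104} (2021), 35--65.

\bibitem{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. \textbf{7} (2020), 271--317.

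\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012), 1001--1059.

\bibitem{Mat} P. Mattila, \emph{Fourier analysis and Hausdorff dimension}, Cambridge University Press, 2015.

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. \textbf{154} (2001), 45--96.

\bibitem{NPS} F. Nazarov, Y. Peres and P. Shmerkin, \emph{Convolutions of Cantor measures without resonance}, Israel J. Math. \textbf{187} (2012), 93--116.

\bibitem{New} S. Newhouse, \emph{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES \textbf{50} (1979), 101--151.

\bibitem{Pal} J. Palis, \emph{Homoclinic orbits, hyperbolic dynamics and dimension of Cantor sets}, Contemp. Math. \textbf{58} (1987), 203--216.

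\bibitem{PSh} Y. Peres and P. Shmerkin, \emph{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 201--221.

\bibitem{PSo} Y. Peres and B. Solomyak, \emph{Self-similar measures and intersections of Cantor sets}, Trans. Amer. Math. Soc. \textbf{350} (1998), 4065--4087.

\bibitem{Rap} A. Rapaport, \emph{A self-similar measure with dense rotations, singular projections and discrete slices}, Adv. Math. \textbf{321} (2017), 529--546.

\bibitem{SS} J. Schmeling and P. Shmerkin, \emph{On the dimension of iterated sumsets}, Recent developments in fractals and related fields, Birkh\"auser, 2010, 55--72.

\bibitem{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019), 319--391.

\bibitem{ShSo} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 5125--5151.

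\bibitem{Tak} Y. Takahashi, \emph{Sums of two self-similar Cantor sets}, J. Math. Anal. Appl. \textbf{477} (2019), 613--626.

\end{thebibliography}

\end{document}
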